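\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\qed}{{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak}}
\newcommand{\R}{{\bf R}}
\newcommand{\E}{{\bf E}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{{\it id}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\begin{document}
\title{The Banach-Mazur compactum: improving John's bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We prove that the Banach-Mazur distance between two $n$-dimensional real
  normed spaces, $n \ge 2$, is at most $\theta n$, where $\theta < 1$ is an
  absolute constant. This answers a question of M.~Lassak and S.~Szarek.
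  The proof rests on R.~Vershynin's selection of a large part of a John
  decomposition. A decomposition of another kind, which mixes contact points
  with Gaussian averages, then gives the bound $(2/\pi + o(1))n$.
  We also show that in no dimension $n \ge 2$ is the Euclidean space a center
  of the Banach-Mazur compactum.
\end{abstract}


\section{Introduction}

Our purpose is to improve by a constant factor the classical upper bound
for the diameter of the Banach-Mazur compactum, and to show that the classical
bound for its radius is never attained.

The Banach-Mazur distance $d(X,Y)$ between $n$-dimensional normed spaces is the
minimum of $\|T\| \|T^{-1}\|$ over all isomorphisms $T : X \to Y$.
In 1948 F.~John \cite{J} proved that $d(X, l_2^n) \le \sqrt{n}$. Consequently,
\begin{equation}                                              \label{Johnbound}
  d(X,Y) \le n
\end{equation}
for all $X$ and $Y$. E.~Gluskin \cite{Gl} found pairs of spaces with
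$d(X,Y) \ge cn$, so the order in (\ref{Johnbound}) is correct.
Much better bounds hold for special classes of spaces, see \cite{T-J};
a recent example is $d(X, l_\infty^n) \le 2n^{2/3}$ \cite{F-N-Y}.
In the plane, the diameter of the compactum is $3/2$ and its radius is
$\sqrt{3/2}$ \cite{St}. For arbitrary pairs in high dimensions, however,
the constant in (\ref{Johnbound}) has not been improved, as far as we know.
M.~Lassak and S.~Szarek (\cite{L-S}, \S 3.2) list the following questions as open.

\begin{itemize}
\item Is the diameter of the compactum at most $\theta n$ for some absolute
  constant $\theta < 1$?
\item Is its radius strictly smaller than $\sqrt{n}$ for $n \ge 3$?
\end{itemize}

\noindent We answer both in the affirmative.

The first answer comes from the extraction theorem of R.~Vershynin \cite{V},
an extension of the restricted invertibility principle \cite{B-Tz}
to John decompositions. Suppose the maximal volume ellipsoid of a symmetric
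convex body is the unit ball. A point of the body whose length is close
to $\sqrt{n}$ has scalar product close to $\pm 1$ with most contact points.
If we select a large well conditioned system of contact points, these signs
almost determine the point. So the body has few long directions, and a
rotation moves them away from those of any other such body. This gives
$$
  d(X,Y) \le \theta n \qquad \mbox{for all $n \ge 2$}.
$$
It matters here that the theorem of \cite{V} allows an arbitrary operator:
this lets us throw away the unsuitable contact points before we select.

The constant $\theta$ so obtained is very close to $1$. In high dimensions
we get a much better one by leaving John's position. We prove that
$$
  d(X,Y) \le \frac{2}{\pi}\, n + C n^{3/4} \log n .
$$
To this end we minimize the sum of the mean widths of a body and of its polar,
keeping both inside a given ball. The minimizer carries a decomposition
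with two kinds of terms, contact points and Gaussian averages. Computing a
Hilbert-Schmidt norm on this decomposition bounds the mean widths with the
best possible constant. The variational approach to positions goes back to
John, and was developed by A.~Giannopoulos and V.~Milman \cite{G-M}.
Our position lies between the distance position of O.~Ader \cite{A}
and the $\ell$-position of T.~Figiel and N.~Tomczak-Jaegermann \cite{F-T}.
We then apply a random rotation, as in \cite{B-G} and \cite{D-M-T}.
This requires a form of Chevet's inequality for orthogonal matrices
with an asymptotically sharp constant.

Finally, a space at distance exactly $\sqrt{n}$ from $l_2^n$ has only finitely
many contact points with its distance ellipsoids. Using this we construct,
for every $n \ge 2$, a space $Z$ such that
$$
  \max_X d(X,Z) < \sqrt{n}.
$$
Its unit ball is a body of revolution close to the Euclidean ball.
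Lassak and Szarek also ask whether the radius is at most $\theta \sqrt{n}$
for an absolute $\theta < 1$. We do not settle that question.

Here is the plan of the paper. The known results we need are collected in
\S \ref{SecPrelim}. The bound $\theta n$ is proved in \S \ref{SecMain}.
The new position is constructed in \S \ref{SecPosition}, and it is used in
\S \ref{SecRotations} to get the constant $2/\pi$.
The radius is treated in \S \ref{SecCenter}.


\section{Preliminaries}                                        \label{SecPrelim}

All spaces are real, and $n \ge 2$. The letters $c, C$ stand for positive
absolute constants, not necessarily the same at each occurrence, and $C(\e)$
depends on $\e$ alone. We write $|\cdot|$ for the Euclidean norm and $D_n$ for
its unit ball. The operator $x \otimes y$ sends $z$ to $\ip{z}{y} x$.
By a {\em body} we mean an origin-symmetric convex body $K$ in $\R^n$;
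its polar is $K^\circ$ and its norm is $\|\cdot\|_K$. We put
$$
  w(K) = \E \max_{x \in K} \ip{g}{x} = \E \|g\|_{K^\circ},
$$
where $g$ is a standard Gaussian vector in $\R^n$.

A body $K$ is {\em in John position} if $D_n$ is the ellipsoid of maximal
volume inside $K$. In this case \cite{J} there are finitely many unit vectors
$u_j \in K \cap K^\circ$ and numbers $c_j > 0$ such that
\begin{equation}                                              \label{decomp}
  \id = \sum c_j \, u_j \otimes u_j, \qquad \sum c_j = n .
\end{equation}
For $x \in K$ this gives $|x|^2 = \sum c_j \ip{x}{u_j}^2 \le n$.
Every body has a linear image in John position.

A system of vectors is {\em $\Lambda$-equivalent to an orthogonal basis} if some
isomorphism $S$ defined on its span, with $\|S\| \|S^{-1}\| \le \Lambda$, carries
it to an orthogonal system of nonzero vectors. Our main tool is the following
result (\cite{V}, Theorem 3.1).

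\begin{theorem} (R.~Vershynin).                                \label{selection}
  Suppose $\id = \sum x_j \otimes x_j$ on a finite dimensional Hilbert space,
  $T$ is an operator on this space with $\|T\| = 1$, and $0 < \e < 1$.
  One can choose a set of indices $\sigma$ with
  $|\sigma| \ge (1-\e) \|T\|_\HS^2$ so that $(Tx_j)_{j \in \sigma}$ is
  $C(\e)$-equivalent to an orthogonal basis.
\end{theorem}

\noindent We shall apply it to a piece of the decomposition (\ref{decomp}).

\begin{corollary}                                              \label{piece}
  Let $u_j$ be unit vectors and $c_j > 0$ be numbers with
  $\sum c_j u_j \otimes u_j \le \id$, and let $0 < \e < 1$.
  There is a linearly independent subsystem $(u_j)_{j \in \sigma}$ with
  $|\sigma| \ge (1-\e) \sum c_j$, such that the orthogonal projection $P$
  onto its span satisfies
  $$
    |Pz| \le C(\e) \Big( \sum_{j \in \sigma} \ip{z}{u_j}^2 \Big)^{1/2}
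    \qquad \mbox{for all $z$}.
  $$
\end{corollary}

\proof
Put $A = \sum c_j u_j \otimes u_j$ and work in the range of $A$.
The vectors $x_j = \sqrt{c_j}\, A^{-1/2} u_j$ decompose the identity there.
The operator $T = A^{1/2} / \|A\|^{1/2}$ has norm one, and
$\|T\|_\HS^2 \ge \trace A = \sum c_j$. Each $Tx_j$ is a positive multiple
of $u_j$. So Theorem \ref{selection} gives a set $\sigma$ of the required size
and an isomorphism $S$, with $\|S\| = 1$ and $\|S^{-1}\| \le C(\e)$, for which
the vectors $Su_j$, $j \in \sigma$, are orthogonal. Their lengths are at least
$1/C(\e)$. Hence, writing $Pz = \sum_{j \in \sigma} a_j u_j$, we have
$(\sum a_j^2)^{1/2} \le C(\e) |SPz| \le C(\e) |Pz|$. It remains to apply the
Cauchy-Schwarz inequality to $|Pz|^2 = \sum_{j \in \sigma} a_j \ip{z}{u_j}$.
\qed

Two more results will be needed in \S \ref{SecPosition} and
\S \ref{SecRotations}. The first is a consequence of the bound for the
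Gaussian $K$-convexity constant of an $n$-dimensional space
(\cite{P}, Theorem 2.5). For the second see \cite{M}, Chapter 5.

\begin{theorem} (G.~Pisier).                                   \label{Pisier}
  Let $K$ be a body, $x : \R^n \to K$ be a measurable map, and
  $W = \E\, x(g) \otimes g$. Then $\E \|Wg\|_K \le C \log n$.
\end{theorem}

\begin{theorem} (M.~Gromov, V.~Milman).                        \label{concentration}
  Let $n \ge 3$, let $U$ be uniformly distributed in $SO(n)$, and let $f$ be
  $1$-Lipschitz in the Hilbert-Schmidt metric. Then
  ${\bf P} \{ f(U) > \E f + t \} \le 2 e^{-cnt^2}$ for $t > 0$.
\end{theorem}

A set is {\em $\delta$-separated} if its distinct points are at distance at
least $\delta$. By comparison of volumes, a $\delta$-separated subset of $D_k$
has at most $(1 + 2/\delta)^k$ points. We also use the standard fact that a
subset of $S^{n-1}$ of diameter $s \le 1$ has normalized measure at most $s^{n-1}$.


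\section{The main result}                                      \label{SecMain}

If $K$ and $L$ are in John position, then $K \subset \sqrt{n} D_n \subset n L^\circ$.
We show that after a rotation these two inclusions can not be both nearly tight.

\begin{theorem}                                                \label{main}
  There is an absolute constant $\theta < 1$ such that for every $n \ge 2$

  (i) any bodies $K$, $L$ in John position admit an orthogonal operator $U$
      with $UK \subset \theta n L^\circ$;

  (ii) $d(X,Y) \le \theta n$ for all $n$-dimensional normed spaces $X$, $Y$.
\end{theorem}

The proof depends on counting the long vectors of a body. For $K$ in John
position let
$$
  F_\e(K) = \{ z \in n^{-1/2} K : \ |z| \ge 1 - \e \} \subset D_n .
$$

\begin{proposition}                                            \label{few}
  For any $\eta, \delta \in (0,1)$ there is a positive $\e \le \delta^2/2$,
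  depending only on $\eta$ and $\delta$, with the following property.
  If $K \subset \R^n$ is in John position, then a $\delta$-separated subset of
  $F_\e(K)$ has at most $2^{n+1} (5/\delta)^{\eta n}$ points.
\end{proposition}

\proof
Let $\Lambda = C(\eta/2) \ge 1$ be the constant from Corollary \ref{piece}, and put
$\e = \eta \delta^2 / (128 \Lambda^2)$. Consider points $x_1, \ldots, x_M \in K$
such that $|x_i| \ge (1-\e) \sqrt{n}$ and $|x_i - x_k| \ge \delta \sqrt{n}$
for $i \ne k$. We have to bound $M$.

Take the decomposition (\ref{decomp}) and set
$d_{ij} = 1 - |\ip{x_i}{u_j}| \in [0,1]$.
Since $(1-t)^2 \le 1 - t^2$ on $[0,1]$,
$$
  \sum_j c_j d_{ij}^2 \le \sum_j c_j \big( 1 - \ip{x_i}{u_j}^2 \big)
  = n - |x_i|^2 \le 2 \e n \qquad \mbox{for every $i$}.
$$
We keep only the contact points that are good for an average $x_i$, namely
those with indices in
$$
  \tau = \Big\{ j : \ \frac{1}{M} \sum_{i \le M} d_{ij}^2 \le \frac{4\e}{\eta} \Big\}.
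$$
By Markov's inequality, $\sum_{j \in \tau} c_j \ge (1 - \eta/2) n$.
Apply Corollary \ref{piece} to $(u_j)_{j \in \tau}$. We get a set
$\sigma \subset \tau$ with $(1-\eta) n \le |\sigma| \le n$, and a projection $P$
whose kernel has dimension at most $\eta n$, such that
\begin{equation}                                              \label{Pz}
  |Pz| \le \Lambda \Big( \sum_{j \in \sigma} \ip{z}{u_j}^2 \Big)^{1/2}
  \qquad \mbox{for all $z$}.
\end{equation}

Since $\sigma \subset \tau$, at least $M/2$ of the indices $i$ satisfy
$\sum_{j \in \sigma} d_{ij}^2 \le 8 \e n / \eta$. Among these, at least
$M / 2^{n+1}$ produce one and the same sequence of signs of
$(\ip{x_i}{u_j})_{j \in \sigma}$, zero being counted as positive.
If $i \ne k$ are two indices from this last group, then
$|\ip{x_i - x_k}{u_j}| = |d_{ij} - d_{kj}|$ for $j \in \sigma$. Thus by (\ref{Pz})
$$
  |P(x_i - x_k)| \le 2 \Lambda \sqrt{8 \e n / \eta} = \delta \sqrt{n} / 2 .
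$$
So the vectors $n^{-1/2} (\id - P) x_i$, with $i$ in this group, lie in the unit
ball of $\ker P$ at mutual distances at least $\delta/2$. Therefore
$M / 2^{n+1} \le (1 + 4/\delta)^{\eta n} \le (5/\delta)^{\eta n}$.
\qed

\noindent{\bf Proof of Theorem \ref{main}.}\ \
Take $\eta = 1/8$ and $\delta = 10^{-7}$, and let $\e$ be given by
Proposition \ref{few}. We prove the theorem with $\theta = 1 - \e$.
Choose maximal $\delta$-separated sets ${\cal N}_K \subset F_\e(K)$ and
${\cal N}_L \subset F_\e(L)$.

Suppose (i) fails for some orthogonal $U$. Then $\ip{Uz}{z'} > 1 - \e$ for some
$z \in n^{-1/2} K$ and $z' \in n^{-1/2} L$. Both vectors lie in $D_n$, so
$z \in F_\e(K)$, $z' \in F_\e(L)$ and $|Uz - z'|^2 \le 2\e \le \delta^2$.
By maximality,
\begin{equation}                                              \label{collision}
  |Up - q| \le 3 \delta \qquad
  \mbox{for some $p \in {\cal N}_K$, $q \in {\cal N}_L$}.
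\end{equation}
Now let $U$ be random, and fix $p$ and $q$. The vector $Up/|p|$ is uniform on the
sphere, and $|p| \ge 1/2$. The inequality in (\ref{collision}) confines this
vector to a set of diameter at most $12\delta$. Since $n \ge 2$, the probability
of (\ref{collision}) is at most
$$
  4^{n+1} (5/\delta)^{n/4} (12 \delta)^{n-1}
  \le 8^n (5/\delta)^{n/4} (12 \delta)^{n/2}
  \le (42\, \delta^{1/4})^n < 1 .
$$
This proves (i).

For (ii), realize $X$ and $Y$ on $\R^n$ so that the unit balls $K$ of $X$ and
$L$ of $Y^*$ are in John position. By (i), $\|U : X \to Y\| \le \theta n$.
Also $\|U^{-1} : Y \to X\| \le 1$, because $L^\circ \subset D_n \subset K$.
\qed


\section{Contact points and Gaussian averages}                 \label{SecPosition}

The previous argument gains on $\|U\|$ and uses the trivial bound for
$\|U^{-1}\|$. To do better we need a position that treats a body and its
polar alike. From now on
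$$
  \kappa = \sqrt{2/\pi},
$$
so that $\E |\ip{g}{u}| = \kappa$ for every unit vector $u$.

\begin{theorem}                                                \label{position}
  Let $r > n^{1/4}$. Every body in $\R^n$ has a linear image $K$ such that

  (i) $K \subset r D_n$ and $K^\circ \subset r D_n$;

  (ii) $\displaystyle w(K) + w(K^\circ)
        \le \frac{\kappa n}{r} \Big( 1 - \frac{n}{r^4} \Big)^{-1} + C r \log n$.
\end{theorem}

\proof
By John's theorem some linear image satisfies (i). Such images form a compact
family, so we may choose among them a body $K$ for which $w(K) + w(K^\circ)$
is minimal.

For almost every $g$, the functional $\ip{g}{\cdot}$ attains its maximum over
$K$ at a single point $x(g)$, and its maximum over $K^\circ$ at a single point
$y(g)$. These points are the gradients at $g$ of $\|\cdot\|_{K^\circ}$ and
$\|\cdot\|_K$. Put
$$
  W = \E\, x(g) \otimes g, \qquad V = \E\, y(g) \otimes g .
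$$
Then $\trace W = w(K)$ and $\trace V = w(K^\circ)$. By dominated convergence,
for any matrix $H$
\begin{equation}                                              \label{derivative}
  \frac{d}{dt} \Big|_{t=0} \E \|e^{tH} g\|_{K^\circ} = \trace (H^* W), \qquad
  \frac{d}{dt} \Big|_{t=0} \E \|e^{tH} g\|_{K} = \trace (H^* V).
\end{equation}
For antisymmetric $H$ these derivatives vanish by rotation invariance.
So $W$ and $V$ are symmetric.

Consider the two sets of contact points, either of which may be empty:
$$
  O = \{ u \in S^{n-1} : ru \in K \}, \qquad
  I = \{ v \in S^{n-1} : rv \in K^\circ \}.
$$
Note that
\begin{equation}                                              \label{uv}
  |\ip{u}{v}| \le r^{-2} \qquad \mbox{for $u \in O$, $v \in I$}.
\end{equation}
The minimality of $K$ yields a substitute for John's decomposition.

\begin{lemma}                                                  \label{mixed}
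  There are finitely many $u_i \in O$, $v_j \in I$ and numbers
  $a_i, b_j \ge 0$ such that
  \begin{equation}                                            \label{mixeddecomp}
    W + \sum a_i \, u_i \otimes u_i = V + \sum b_j \, v_j \otimes v_j .
  \end{equation}
\end{lemma}

\proof
Let ${\cal S}$ be the compact set of symmetric matrices formed by $W - V$,
by all $u \otimes u$ with $u \in O$, and by all $- v \otimes v$ with $v \in I$.
Suppose $0$ is not in its convex hull. Then there is a symmetric $H$ with
$\trace (HS) < 0$ for all $S \in {\cal S}$. Put $K_t = e^{tH} K$, so that
$K_t^\circ = e^{-tH} K^\circ$. We have $\ip{Hu}{u} < 0$ on $O$ and
$\ip{Hv}{v} > 0$ on $I$. By compactness, $K_t$ satisfies (i) for small $t > 0$.
But by (\ref{derivative}) the derivative of $w(K_t) + w(K_t^\circ)$ at zero is
$\trace H(W - V) < 0$. This contradicts the choice of $K$.

Thus $\lambda (W - V) + \sum a_i u_i \otimes u_i - \sum b_j v_j \otimes v_j = 0$
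with nonnegative coefficients that are not all zero. If $\lambda = 0$, the two
sums are equal to the same nonzero matrix $A$, and (\ref{uv}) gives
$$
  \frac{(\trace A)^2}{n} \le \trace A^2
  = \sum_{i,j} a_i b_j \ip{u_i}{v_j}^2 \le \frac{(\trace A)^2}{r^4} .
$$
This is impossible since $r^4 > n$. So we can divide by $\lambda$.
\qed

Denote the matrix in (\ref{mixeddecomp}) by $A$, and put $a = \sum a_i$,
$b = \sum b_j$. Then
$$
  m := \trace A = w(K) + a = w(K^\circ) + b .
$$
We compute $\|A\|_\HS^2$ by multiplying the two sides of (\ref{mixeddecomp}):
$$
  \frac{m^2}{n} \le \|A\|_\HS^2
  = \trace (WV) + \sum_j b_j \ip{Wv_j}{v_j} + \sum_i a_i \ip{Vu_i}{u_i}
    + \sum_{i,j} a_i b_j \ip{u_i}{v_j}^2 .
$$
Since $y(g) \in K^\circ$, Theorem \ref{Pisier} bounds the first term:
$$
  \trace (WV) = \E \ip{Wg}{y(g)} \le \E \|Wg\|_K \le C \log n .
$$
Next, $x(g) \in K$ and $r v_j \in K^\circ$, so
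$$
  \ip{Wv_j}{v_j} = \E \ip{x(g)}{v_j} \ip{g}{v_j}
  \le r^{-1} \E |\ip{g}{v_j}| = \kappa / r .
$$
In the same way $\ip{Vu_i}{u_i} \le \kappa / r$. By (\ref{uv}), the last term is at
most $ab/r^4 \le m^2/r^4$. Since $a + b = 2m - w(K) - w(K^\circ)$, we arrive at
$$
  \frac{\kappa}{r} \big( w(K) + w(K^\circ) \big)
  \le C \log n + \frac{2\kappa}{r}\, m - \Big( \frac{1}{n} - \frac{1}{r^4} \Big) m^2 .
$$
The maximum of the right hand side over all real $m$ equals
$$
  C \log n + \frac{\kappa^2 n}{r^2} \Big( 1 - \frac{n}{r^4} \Big)^{-1} .
$$
This gives (ii), and Theorem \ref{position} is proved.
\qed

The constant $\kappa$ in (ii) can not be lowered. Indeed, let $K = T[-1,1]^n$
satisfy (i). Then $|(T^{-1})^* e_i| \le r$, hence $|Te_i| \ge 1/r$, and
$w(K) = \kappa \sum |Te_i| \ge \kappa n / r$.


\section{Random rotations}                                     \label{SecRotations}

We now combine Theorem \ref{position} with a random rotation.

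\begin{theorem}                                                \label{twopi}
  For all $n$-dimensional normed spaces $X$ and $Y$,
  $$
    d(X,Y) \le \frac{2}{\pi}\, n + C n^{3/4} \log n .
  $$
\end{theorem}

The norm of a Gaussian operator is bounded by the inequality of S.~Chevet \cite{C},
whose sharp constant is due to Y.~Gordon \cite{Go}. The usual passage to
orthogonal operators through the polar decomposition (see \cite{T-J})
loses an absolute factor. J.~Tropp \cite{Tr} showed that this loss disappears
for matrices with $o(n)$ orthonormal columns. We need to know that it disappears
for square matrices as well, if the bodies have small mean width.

\begin{lemma}                                                  \label{Chevet}
  Let $n \ge 3$, let $A, B \subset D_n$ be bodies, and put $w = w(A) + w(B)$.
  If $U$ is uniformly distributed in $SO(n)$, then
  $$
    \E \max_{x \in A,\ y \in B} \ip{Ux}{y}
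    \le \frac{1}{\sqrt{n}} \Big( w + C + \frac{C w^2}{\sqrt{n}} \Big).
  $$
\end{lemma}

\proof
We follow S.~Chatterjee's proof of the Sudakov-Fernique inequality \cite{Ch},
with integration by parts on $SO(n)$ in place of the Gaussian one.
Non-Gaussian comparisons of this kind appear in \cite{N-P-V}.

Denote the maximum by $f(U)$. The function $f$ is $1$-Lipschitz, and
$0 \le f \le 1$. Choose $\frac{1}{n}$-nets in $A$ and in $B$, each with at most
$(3n)^n$ points. Enumerate all pairs of net points as $(x_i, y_i)_{i \le N}$,
where $N \le (3n)^{2n}$, and put $\phi_i(U) = \ip{Ux_i}{y_i}$.
Then $f \le \max_i \phi_i + 2/n$.

For $a < b$ let $E_{ab} = e_a \otimes e_b - e_b \otimes e_a$, and let
$\partial_{ab} F(U)$ be the derivative of $F(U e^{tE_{ab}})$ at $t = 0$.
Since $\sum_{a<b} E_{ab}^2 = -(n-1) \id$, we have
$\sum_{a<b} \partial_{ab}^2 \phi_i = -(n-1) \phi_i$. Define
$$
  \xi_i = \sqrt{n-1}\, \phi_i(U), \qquad
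  \Gamma_{ij} = \sum_{a<b} \partial_{ab} \phi_i(U) \, \partial_{ab} \phi_j(U).
$$
By invariance of the Haar measure, each $\partial_{ab}$ can be integrated by parts.
Hence for every smooth $F : \R^N \to \R$
\begin{equation}                                              \label{parts}
  \E\, \xi_i F(\xi) = \E \sum_j \Gamma_{ij} \, \partial_j F(\xi).
\end{equation}
So $\Gamma$ plays the part of a covariance matrix, and we estimate the
corresponding increments $\Delta_{ij} = \Gamma_{ii} + \Gamma_{jj} - 2 \Gamma_{ij}$.

Fix $i$ and $j$, and write
$$
  \bar{x} = \frac{x_i + x_j}{2}, \quad \bar{y} = \frac{y_i + y_j}{2}, \quad
  s = x_i - x_j, \quad z = y_i - y_j .
$$
Then $\phi_i - \phi_j = \trace (U^* M)$, where
$M = \bar{y} \otimes s + z \otimes \bar{x}$. With $Q = U^* M$ we get
$$
  \Delta_{ij} = \sum_{a<b} (Q_{ab} - Q_{ba})^2 = \|M\|_\HS^2 - \trace Q^2 .
$$
Put $q_i = |x_i|^2 + |y_i|^2$. The first term is
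\begin{align*}
  \|M\|_\HS^2
  &= |\bar{y}|^2 |s|^2 + |\bar{x}|^2 |z|^2
     + \tfrac12 \big( |x_i|^2 - |x_j|^2 \big) \big( |y_i|^2 - |y_j|^2 \big) \\
  &\le |s|^2 + |z|^2 + (q_i - q_j)^2 .
\end{align*}
For the second term note that $\bar{x} \in A$ and $\bar{y} \in B$, whence
$|\ip{U\bar{x}}{\bar{y}}| \le f(U)$. Therefore
\begin{align*}
  \trace Q^2
  &= \ip{Us}{\bar{y}}^2 + \ip{U\bar{x}}{z}^2 + 2 \ip{Us}{z} \ip{U\bar{x}}{\bar{y}} \\
  &\ge - f(U) \big( |s|^2 + |z|^2 \big).
\end{align*}
Altogether,
\begin{equation}                                              \label{increments}
  \Delta_{ij} \le \big( 1 + f(U) \big) \big( |x_i - x_j|^2 + |y_i - y_j|^2 \big)
  + (q_i - q_j)^2 .
\end{equation}

Let $\rho = \E f + n^{-1/4}$. We compare $\xi$ with the Gaussian vector
$$
  \zeta_i = \sqrt{1 + \rho}\, \big( \ip{g}{x_i} + \ip{g'}{y_i} \big) + g_0 q_i ,
$$
where $g, g' \in \R^n$ and $g_0 \in \R$ are standard Gaussian, independent of
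each other and of $U$. As $0 \le q_i \le 2$, we have
$\E \max_i \zeta_i \le \sqrt{1 + \rho}\, w + 1$. By (\ref{increments}),
$$
  \Delta_{ij} - \E (\zeta_i - \zeta_j)^2 \le 8 \, (f(U) - \rho)_+ .
$$
Set $\beta = n^2$, and define
$$
  \Psi(v) = \frac{1}{\beta} \log \sum_{i \le N} e^{\beta v_i}, \qquad
  \psi(t) = \E\, \Psi \big( \sqrt{t}\, \xi + \sqrt{1-t}\, \zeta \big).
$$
The numbers $p_i = \partial_i \Psi$ are positive with sum one, and
$\partial_i \partial_j \Psi = \beta (p_i \delta_{ij} - p_i p_j)$.
Using (\ref{parts}) and Gaussian integration by parts, we obtain for $0 < t < 1$
$$
  \psi'(t) = \frac{\beta}{4}\, \E \sum_{i,j} p_i p_j
    \big( \Delta_{ij} - \E (\zeta_i - \zeta_j)^2 \big)
  \le 2 \beta \, \E (f - \rho)_+ .
$$
By Theorem \ref{concentration}, the right hand side is at most
$4 n^2 e^{-c\sqrt{n}} \le C$. Moreover,
$0 \le \Psi(v) - \max_i v_i \le \beta^{-1} \log N \le C$.
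Hence $\E \max_i \xi_i \le \E \max_i \zeta_i + C$, which yields
\begin{equation}                                              \label{selfbound}
  \sqrt{n-1}\; \E f \le \big( 1 + \E f + n^{-1/4} \big)^{1/2} \, w + C .
\end{equation}
Since $\E f \le 1$, this first gives $\E f \le C (w+1) / \sqrt{n}$.
Substitute this bound back into the right hand side of (\ref{selfbound}), and use
$w \le 2\sqrt{n}$ and $w n^{-1/4} \le 1 + w^2/\sqrt{n}$. The lemma follows.
\qed

\noindent{\bf Proof of Theorem \ref{twopi}.}\ \
We may assume $n \ge 3$. Take $r = n^{3/8}$, and put the unit balls $K$ of $X$
and $L$ of $Y$ in the position of Theorem \ref{position}. Then both
$w(K) + w(K^\circ)$ and $w(L) + w(L^\circ)$ are at most
\begin{equation}                                              \label{widths}
  \kappa n^{5/8} + C n^{3/8} \log n .
\end{equation}
Apply Lemma \ref{Chevet} to $A = K/r$ and $B = L^\circ / r$.
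Here $w \le C n^{1/4}$, so
$$
  \E \|U : X \to Y\| \le n^{-1/8} \big( w(K) + w(L^\circ) \big) + C n^{1/4} .
$$
The operator $U^{-1}$ has the same distribution as $U$. So, likewise,
$$
  \E \|U^{-1} : Y \to X\| \le n^{-1/8} \big( w(L) + w(K^\circ) \big) + C n^{1/4} .
$$
Adding these and using (\ref{widths}), we find a rotation $U$ with
$$
  \|U\| + \|U^{-1}\| \le 2 \kappa \sqrt{n} + C n^{1/4} \log n .
$$
Since $\|U\| \|U^{-1}\| \le \frac14 (\|U\| + \|U^{-1}\|)^2$ and
$\kappa^2 = 2/\pi$, the theorem follows.
\qed

No other choice of positions makes this argument give a smaller constant.
To see this, let the unit balls of $X$ and $Y$ be the images of the unit ball of
$l_1^n$ under $S$ and $T$. For every $j$
$$
  \E \|U : X \to Y\| \ge \E \|T^{-1} U S e_j\|_1
  \ge \frac{\kappa}{\sqrt{n}} \, |Se_j| \sum_i |(T^{-1})^* e_i| ,
$$
and the same holds for $U^{-1}$ with $S$ and $T$ interchanged.
As $\max_j |Se_j| \cdot \sum_i |(S^{-1})^* e_i| \ge n$, and similarly for $T$, we
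get $\E \|U\| \cdot \E \|U^{-1}\| \ge 2n/\pi$. Of course these two spaces are
isometric, and we do not claim that $2/\pi$ is the true asymptotic constant for
the diameter.


\section{Centers of the compactum}                             \label{SecCenter}

The largest distance from $l_2^n$ to an $n$-dimensional space is $\sqrt{n}$.
For $n = 2$, W.~Stromquist \cite{St} found a better center.
We show that one exists in every dimension.

\begin{theorem}                                                \label{center}
  For every $n \ge 2$ there is an $n$-dimensional normed space $Z$ such that
  $\max_X d(X,Z) < \sqrt{n}$, the maximum being taken over all
  $n$-dimensional normed spaces $X$.
\end{theorem}

The dimension is fixed throughout this section. Let ${\cal J}$ be the set of
norms on $\R^n$ with $|x| / \sqrt{n} \le \|x\| \le |x|$. It is compact under
uniform convergence on the sphere, and it represents every $n$-dimensional space.
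To a norm in ${\cal J}$ we attach its outer and inner contact sets
$$
  O = \{ x \in S^{n-1} : \|x\| = 1/\sqrt{n} \}, \qquad
  I = \{ y \in S^{n-1} : \|y\| = 1 \}.
$$
For a smooth even function $\phi$ on the sphere put
$$
  N_t(x) = |x| \, \big( 1 + t \phi(x/|x|) \big)^{1/2} .
$$
For small $t$ the Hessian of $N_t^2$ is uniformly close to $2\,\id$ away from the
origin, so $N_t$ is a norm. Let $Z_t = (\R^n, N_t)$.

\begin{lemma}                                                  \label{perturb}
  Let $X_k \to X$ in ${\cal J}$, and let $t_k \to 0$ be positive numbers.
  Suppose $\phi < 0$ on the set $O$ and $\phi > 0$ on the set $I$ attached to $X$.
  Then $d(X_k, Z_{t_k}) < \sqrt{n}$ for all large $k$.
\end{lemma}

\proof
Consider the ratio $N_{t_k}(x) / \|x\|_{X_k}$ on the sphere. Where $\phi < 0$, it
is less than $\sqrt{n}$ by the definition of ${\cal J}$. On the compact set
$\{\phi \ge 0\}$, which misses $O$, it converges uniformly to $1/\|x\|_X < \sqrt{n}$.
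So for large $k$ the ratio is everywhere less than $\sqrt{n}$. In the same way
it is everywhere greater than $1$.
\qed

The next lemma is the limiting case of Proposition \ref{few}. The decomposition
in its proof is that of Ader \cite{A}, extended to all dimensions by
F.~Grundbacher and T.~Kobos \cite{G-K}.

\begin{lemma}                                                  \label{finite}
  If $X \in {\cal J}$ and $d(X, l_2^n) = \sqrt{n}$, then $O$ and $I$ are disjoint
  and $O \cup I$ is $n^{-1/2}$-separated.
\end{lemma}

\proof
Both sets are nonempty, since otherwise $d(X, l_2^n) < \sqrt{n}$.
The convex hulls of $\{ x \otimes x : x \in O \}$ and
$\{ y \otimes y : y \in I \}$ intersect. Otherwise, as all these matrices have
trace one, some quadratic form $\phi$ would be negative on $O$ and positive on $I$.
The spaces $Z_t$ would then be Euclidean, and Lemma \ref{perturb} would give
$d(X, l_2^n) < \sqrt{n}$. So
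$$
  A = \sum a_i \, x_i \otimes x_i = \sum b_j \, y_j \otimes y_j
$$
for some $x_i \in O$, $y_j \in I$ and positive weights with
$\sum a_i = \sum b_j = 1$.

At a point $y \in I$ the unit ball of $X$ touches $D_n$ from outside,
so $\|y\|_{X^*} = 1$. Thus
\begin{equation}                                              \label{unbiased}
  |\ip{x}{y}| \le n^{-1/2} \qquad \mbox{for $x \in O$, $y \in I$}.
\end{equation}
Hence $\trace A^2 \le 1/n$, which together with $\trace A = 1$ forces $A = \id / n$.
Now every $x \in O$ satisfies $\sum b_j \ip{x}{y_j}^2 = 1/n$, and by
(\ref{unbiased}) we must have $\ip{x}{y_j} = \pm n^{-1/2}$ for all $j$.
The vectors $y_j$ span $\R^n$, so two different points of $O$ differ in one of
these signs, and are at distance at least $2 n^{-1/2}$. The same argument applies
to $I$. Finally, for $x \in O$ and $y \in I$, (\ref{unbiased}) gives
$|x - y|^2 \ge 2 - 2n^{-1/2} \ge 1/n$.
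\qed

It remains to find one function $\phi$ that suits all such pairs $O$, $I$.
A rapidly oscillating function of one coordinate will do.

\begin{lemma}                                                  \label{oscillation}
  For every $\delta \in (0,1)$ there is a smooth even function $\phi$ on $S^{n-1}$
  with the following property. If $O$ and $I$ are disjoint symmetric subsets of the
  sphere whose union is $\delta$-separated, then for some orthogonal $U$ we have
  $\phi < 0$ on $UO$ and $\phi > 0$ on $UI$.
\end{lemma}

\proof
Such a union has the form $\{ \pm x_1, \ldots, \pm x_m \}$, where
$m \le m_0 = m_0(n,\delta)$ and $|\ip{x_i}{x_j}| \le 1 - \delta^2/2$ for $i \ne j$.
Let $\mu$ be the uniform probability on the sphere. Fix a positive integer $p$
so large that
\begin{equation}                                              \label{choiceofp}
  m_0 (1 - \delta^2/2)^{2p} < \frac12, \qquad
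  m_0 \int \ip{e_1}{v}^{2p} \, d\mu(v) < \frac12 .
\end{equation}
We claim that $\phi(x) = \cos ( k \ip{x}{e_1}^{2p} )$ works for some integer $k$.
Since $U^* e_1$ can be any unit vector, we need the following: for every system
$(x_i)$ as above and all signs $\e_i$ there is $v \in S^{n-1}$ with
\begin{equation}                                              \label{signs}
  \e_i \cos \big( k \ip{x_i}{v}^{2p} \big) > 0 \qquad \mbox{for all $i \le m$}.
\end{equation}

Assume that for every $k$ this fails for some system $(x_i^{(k)})$ and some signs.
Along a subsequence, $m$ and the signs are constant and $x_i^{(k)} \to x_i$.
Fix a nonzero $a \in {\bf Z}^m$ and put
$$
  F_k(v) = \sum_i a_i \ip{x_i^{(k)}}{v}^{2p}, \qquad
  F(v) = \sum_i a_i \ip{x_i}{v}^{2p} .
$$
If $|a_j|$ is the largest coefficient, then (\ref{choiceofp}) gives
$|F(x_j)| > |a_j|/2 > \int |F| \, d\mu$. So the polynomial $F$ is not constant on
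the sphere, and its spherical gradient $\nabla F$ is nonzero almost everywhere.
Take a smooth function $0 \le \chi \le 1$ with compact support in
$\{ \nabla F \ne 0 \}$. For large $k$, integration by parts gives
$$
  \Big| \int \chi \, e^{ikF_k} \, d\mu \Big|
  \le \frac{1}{k} \int \Big| \operatorname{div}
     \frac{\chi \nabla F_k}{|\nabla F_k|^2} \Big| \, d\mu \longrightarrow 0,
$$
because $F_k \to F$ with all derivatives. As $\int \chi \, d\mu$ can be taken
arbitrarily close to $1$, we conclude that $\int e^{ikF_k} \, d\mu \to 0$.

This holds for every nonzero $a$. By Weyl's criterion, the distribution of
$( k \ip{x_i^{(k)}}{v}^{2p} )_{i \le m}$ modulo $2\pi$ tends weakly to the uniform
measure on the torus. The conditions (\ref{signs}) define a nonempty open subset of
the torus. So they hold for some $v$ when $k$ is large, a contradiction.
\qed

\noindent{\bf Proof of Theorem \ref{center}.}\ \
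Take $\phi$ from Lemma \ref{oscillation} with $\delta = n^{-1/2}$.
Suppose that none of the spaces $Z_t$ with small $t > 0$ is as required.
Then there are $t_k \to 0$, $t_k > 0$, and $X_k \in {\cal J}$ with
$d(X_k, Z_{t_k}) \ge \sqrt{n}$. We may assume that $X_k \to X$ in ${\cal J}$.
Since $Z_{t_k}$ tends to $l_2^n$, we have $d(X, l_2^n) = \sqrt{n}$.
By Lemmas \ref{finite} and \ref{oscillation}, after applying one orthogonal
operator to $X$ and to all $X_k$, the function $\phi$ is negative on $O$ and
positive on $I$. Lemma \ref{perturb} then gives $d(X_k, Z_{t_k}) < \sqrt{n}$ for
large $k$, which is a contradiction.
\qed

This argument uses compactness and gives no estimate of the gain as a function
of $n$. Whether the Euclidean space is an asymptotically optimal center
remains open.


\end{document}
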